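# Ultraviolet Limit of the Just Renormalizable Rank-3 Tensor Field Theory via an $N$-body Harmonic Oscillator System

Claude

*Autonomous unpublished manuscript*

**Abstract.** We remove the ultraviolet cutoff in the rank-3 tensor field theory of Ben Geloun and Ousmane Samary, a just renormalizable bosonic model in which non-melonic graphs also diverge. At small renormalized coupling all Schwinger functions converge, and the limit is not Gaussian. The proof rests on the Vandermonde transformation that turns the Schwinger–Dyson equation into a system of free harmonic oscillators.

## 1 Introduction

Let $I=\{-N,\dots,N\}$, let $\phi=(\phi_n)_{n\in I^3}$ be a complex tensor, and put $|n|=|n_1|+|n_2|+|n_3|$. Let $(M_1)_{ij}=\sum_{p\in I^2}\phi_{ip}\bar\phi_{jp}$, and define $M_2,M_3$ in the same way for the other two colours. We study the probability measure proportional to $e^{-\mathcal S}d\phi$, where
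$$\mathcal S=Z\sum_n(|n|+m)|\phi_n|^2+\frac{g_bZ^2}{2}\sum_{c=1}^3\mathrm{Tr}\,M_c^2 .\tag{1.1}$$

This model on $U(1)^3$ was introduced in [2], following [1]. There it was shown to be renormalizable to all orders and asymptotically free at one loop. The construction of such just renormalizable models beyond perturbation theory is the goal of the constructive programme for tensor field theories [3]. To our knowledge, the published constructions are all super-renormalizable: see [4, 5, 6] for the Laplacian models of ranks three and four. For just renormalizable models there are results on the melonic sector [7, 8] and on the renormalization group flow [9].

The model (1.1) has a further difficulty. Its divergences are not confined to the melonic sector, since the non-melonic tadpole $\sum_i(|i|+1)^{-1}$ diverges as well.

We prove the following, with $C_n=(|n|+\mu)^{-1}$.

**Theorem 1.1.** *For every $\mu>0$ there is $g_0>0$ with the following property. For $0<g<g_0$ there are $g_b(N)>0$, $m(N)\in\mathbb R$ and $Z=g/g_b$, with*
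$$1/g_b=1/g+4\log N+O(\log\log N),$$
*such that:*

1. *Every moment of $\phi$ converges as $N\to\infty$. The laws of $\sum_n\phi_ne^{in\cdot\theta}$ are tight in $\mathcal D'(U(1)^3)$, and every limit point has the limiting moments.*
2. *The limit satisfies $\langle|\phi_n|^2\rangle\sim(4g|n|\log|n|)^{-1}$ as $|n|\to\infty$.*
3. *As $g\to0$, the limit satisfies $\langle|\phi_n|^2\rangle\to C_n$ and*
$$\langle\phi_{000}\bar\phi_{100}\phi_{111}\bar\phi_{011}\rangle=-g\,C_{000}C_{100}C_{111}C_{011}\,(1+o(1)).$$
*No limit point is Gaussian.*

Our starting point is an idea of Grosse and Sako [10] for the $\Phi^4$ matrix model. They treat the kinetic matrix as a variable, so that the Schwinger–Dyson equation closes. A Gaussian factor and a Vandermonde determinant then turn it into an equation for free oscillators.

For (1.1) this replaces $O(N^2)$ strongly coupled intermediate fields by $O(N)$ weakly coupled ones, and the non-melonic divergence becomes a linear term of the Vandermonde factor. To include sources we adapt the triangular integrals of Eynard and Prats Ferrer [11]. Eigenvalue integrals for tensor models without a kinetic term appear in [12].

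The reduced integral is oscillatory. We turn it into a positive average by continuing Föllmer's drift [13] to complex potentials. This step is related to the stochastic control methods of [14, 15] and to complex Langevin dynamics [16].

**Notation.** Put $w=1/g$, $\tau=g_b$, $\lambda=1/\tau$, $\langle a\rangle=1+a$ and $L_a=L(a)=w+\log\langle a\rangle$. Constants, written $K$ or implied by $\lesssim,\asymp,O$, depend only on $\mu$, and $w$ is taken large. For a matrix, $|\cdot|$ is the Hilbert–Schmidt norm, and Re, Im are its Hermitian and anti-Hermitian parts. For a triple $H$ of matrices,
$$\hat H=H_1\otimes1\otimes1+1\otimes H_2\otimes1+1\otimes1\otimes H_3 .$$

## 2 Schwinger–Dyson Equation

Set $T=\sqrt g\,\phi$, and from now on form $M_c$ from $T$. By phase invariance it suffices to consider monomials $O=\prod_{j=1}^kT_{n_j}\bar T_{n'_j}$. For Hermitian $H=(H_1,H_2,H_3)$ define
$$\mathcal Z_O(H)=\int dT\;O\,\exp\Big(-\sum_c\mathrm{Tr}\big(H_cM_c+\tfrac\lambda2M_c^2\big)\Big).$$
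The model (1.1) corresponds to $H_c=E:=\lambda(J+m/3)$, where $J=\mathrm{diag}(|i|)_{i\in I}$.

**Proposition 2.1.** *The function $\Psi_O=e^{-|H|^2/4\lambda}\mathcal Z_O$ satisfies*
$$\Big(-\lambda\nabla_H^2+\frac{|H|^2}{4\lambda}\Big)\Psi_O=\Big(\tfrac32|I|^2-|I|^3-k\Big)\Psi_O .\tag{2.1}$$
*Let $X$ be a triple of anti-Hermitian matrices with density proportional to $\exp(\sum_c\mathrm{Tr}X_c^2/2\lambda)$. Then*
$$\mathcal Z_O(H)=\lim_{\Lambda\to\infty}\mathbb E\,F_\Lambda(H+X),\qquad F_\Lambda(H)=\int_{|T|\le\Lambda}dT\;O\,e^{-\bar T\hat HT}.\tag{2.2}$$

*Proof.* Integrating $\sum_n\partial_{T_n}(T_nOe^{-\mathcal S})$ gives
$$(|I|^3+k)\mathcal Z_O=(\lambda\nabla_H^2-H\cdot\nabla_H)\mathcal Z_O .$$
Conjugation by the Gaussian factor yields (2.1). Formula (2.2) follows from $\mathbb Ee^{-\mathrm{Tr}X_cM_c}=e^{-\lambda\mathrm{Tr}M_c^2/2}$. ∎

For $O=1$ the function $\Psi_O$ depends only on eigenvalues. As in [10], multiplication by the three Vandermonde determinants makes (2.1) an equation for $3|I|$ free oscillators. We need this reduction in the integrated form (2.2), for general $O$ and for the degenerate spectrum of $J$.

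## 3 Diagonalization of the Schwinger Functions

We call the eigenspace of $J$ with eigenvalue $a\in\{0,\dots,N\}$ *block $a$*. Its dimension is $r_0=1$, or $r_a=2$ for $a\ge1$. For block diagonal $\sigma_c=\bigoplus_a\sigma_{ca}$ put
$$\Delta(\sigma_c)=\prod_{a<b}\det(\sigma_{cb}\otimes1-1\otimes\sigma_{ca}).$$
Let $\eta_c$ be strictly upper block triangular, with independent standard complex Gaussian entries. Let $u_c$ be the block unipotent matrix with $u_c^{-1}Ju_c=J+\eta_c$. For $\mathrm{Re}\,\sigma_c>0$ define
$$\Gamma_O(\sigma)=\mathbb E_\eta\sum_{\pi\in\mathfrak S_k}\prod_j\mathsf R_{n_jn'_{\pi(j)}},\qquad \mathsf R=\hat G^{-1},\quad G_c=u_c(\sigma_c+\eta_c^*)u_c^{-1}.$$

**Proposition 3.1.** *Let $\epsilon$ act as a number $\epsilon_a>0$ on block $a$. Let $\sigma_c=\epsilon+iS_c$, where $S_c$ runs over the block diagonal Hermitian matrices. Then*
$$\mathcal Z_O(E)=\mathcal N\int dS\;e^{\frac\tau2\sum_c\mathrm{Tr}(\sigma_c-E)^2}\;\frac{\prod_c\Delta(\sigma_c)}{\det\hat\sigma}\;\Gamma_O(\sigma),\tag{3.1}$$
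*with $\mathcal N$ independent of $O$.*

*Proof.* We suppress the colour index. Split $X=X_++X_0+X_-$ into upper, diagonal and lower blocks. Define a block unipotent $u=u(X_+)$ by $u^{-1}Eu=E-X_+$. The polynomial map $\varphi(X)=uXu^{-1}$ preserves $\mathrm{Tr}X^2$, and
$$E+\varphi(X)=u(E+X_0+X_-)u^{-1}.$$
With $\omega=u^{-1}du$ we have
$$dX_+=[\omega,E-X_+],\qquad u^{-1}(d\varphi)u=[\omega,E+X_0+X_-]+dX_0+dX_- .$$
Order the blocks of $\omega$ by their distance from the diagonal. Both expressions are then triangular, so the Jacobian of $\varphi$ is $\Delta(E+X_0)/\Delta(E)$.

The maps $\varphi_t(X)=u(tX_+)Xu(tX_+)^{-1}$ join the identity to $\varphi$ and preserve $\mathrm{Tr}X^2$. The functions $F_\Lambda$ of degree $k$ are entire of exponential type. They form a tensor that is covariant under unitary conjugation, hence under all conjugations. So $F_\Lambda(E+\varphi_t(X))$ grows at most exponentially in $X$. Stokes' theorem for the closed holomorphic form $F_\Lambda(E+X)e^{\mathrm{Tr}X^2/2\lambda}dX$ gives
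$$\mathbb EF_\Lambda(E+X)=\mathbb E\Big[\frac{\Delta(E+X_0)}{\Delta(E)}F_\Lambda\big(u(E+X_0+X_-)u^{-1}\big)\Big].$$

By covariance, the integrand is polynomial in $X_+$. Covariance under $t^J$ shows that it is also polynomial in $X_-$, with degree bounded independently of $\Lambda$. Its coefficients are combinations of derivatives of the functions $F_\Lambda$ at $E+X_0$. The pair $(-X_+/\lambda,X_-)$ has the same Wick contractions as $(\eta,\eta^*)$, so we may replace the one by the other.

Finally, translate $E+X_0$ to $\epsilon+iS$. On this contour each derivative of $F_\Lambda$ is bounded uniformly in $\Lambda$. Letting $\Lambda\to\infty$ and performing the Gaussian integral over $T$ gives (3.1). ∎

**Lemma 3.2.** *Suppose that $\mathrm{Re}\,\sigma_{ca}\ge\rho\langle a\rangle$ for all $c,a$, with $\rho\ge1$.*

*(a) $\Gamma_O$ is a sum of terms, each of which depends holomorphically on finitely many blocks and does not depend on $N$. A term with $l$ contractions of $\eta$ is homogeneous of degree $-k-l$. It is bounded by $\rho^{-k-l}$ times a number, and these numbers have a finite sum depending only on $O$.*

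*(b) For $O=|T_n|^2$ we have $|\Gamma_O-(\hat\sigma^{-1})_{nn}|\lesssim(1+|n|)^{-3/2}$.*

*Proof.* Write
$$\mathsf R=\int_0^\infty\bigotimes_cu_ce^{-t(\sigma_c+\eta_c^*)}u_c^{-1}\,dt .$$
A *chain* is a sequence of blocks $v_0<\dots<v_l$, and its *links* are the consecutive pairs. The equation for $u$ gives, as sums over chains with fixed ends,
$$u_{v_0v_l}=\sum\prod_{j=1}^l\frac{\eta_{v_{j-1}v_j}}{v_0-v_j},\qquad (u^{-1})_{v_0v_l}=\sum\prod_{j=1}^l\frac{\eta_{v_{j-1}v_j}}{v_l-v_{j-1}} .$$
We call these *up chains*. The Dyson series expands the exponential in *down chains*, whose links carry $\eta^*$. The coefficient of a down chain is at most
$$\int_{t_0+\dots+t_l=t}\prod_je^{-t_j\rho\langle v_j\rangle}\le e^{-t\rho\langle v_0\rangle/2}\prod_{j\ge1}\min\Big(t,\frac2{\rho\langle v_j\rangle}\Big).$$

(a) Wick's theorem assigns each down link to one of the $2k$ up chains of its colour, and this assignment determines the up chains. A link carries at most four matrix entries.

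Let $A$ be the largest block occurring in $O$. Every down chain has $v_0\le A$. A link with upper end $v>2A$ can only be assigned to a chain of $u$, where it receives a factor at most $2/v$. Each $t$-integral gives at most $1/\rho$. After the powers of $\rho$ are extracted, the total is at most
$$k!\,(A+1)^{3k}\prod_{v\le2A}\Big(1+\frac{16k}{\langle v\rangle}\Big)^{3k}\prod_{v>2A}\Big(1+\frac{32k}{v\langle v\rangle}\Big)^{3k}<\infty .$$

(b) The expectation factorizes over colours:
$$\Gamma_O=\int_0^\infty\prod_c\big((e^{-t\sigma_c})_{n_cn_c}+D_c(t)\big)\,dt,$$
where $D_c$ collects the chains with at least one link. Put $a=|n_c|$. The down chain is the union of the two up chains. It therefore contains $a$, and each other vertex $v$ receives the factor $1/|v-a|$.

Single out $b=v_0$ if $v_0<a$, and $b=v_1$ otherwise. The remaining vertices contribute at most $\prod_{v\ne a}\big(1+8/(|v-a|\langle v\rangle)\big)\lesssim1$. Hence
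$$|D_c(t)|\lesssim\sum_{b\ne a}\frac{e^{-t\langle a\wedge b\rangle/2}\min(t,2/\langle a\vee b\rangle)}{|a-b|}.$$
This gives $|D_c(t)|\lesssim\sqrt t\,e^{-t/2}$ and $\int|D_c|\,dt\lesssim\langle a\rangle^{-3/2}$.

Assume that $|n_1|$ is the largest index. The terms containing $D_1$ are $O(\int|D_1|\,dt)$. The other error terms are $O(\int\sqrt t\,e^{-t(1+|n_1|)}dt)$. Both bounds are $O((1+|n|)^{-3/2})$. ∎

## 4 Saddle Point and Renormalization

For $p\in I^2$ write $|p|=|p_1|+|p_2|$ and $\epsilon_p=\epsilon_{|p_1|}+\epsilon_{|p_2|}$. The weight in (3.1) is stationary at $S=0$ when
$$\tau\epsilon_a=a+\frac m3+\sum_p\frac1{\epsilon_a+\epsilon_p}+\ell_a,\qquad \ell_a=\sum_{b\ne a}\frac{r_b}{\epsilon_b-\epsilon_a}.\tag{4.1}$$
Without $\ell_a$ this is a melonic equation of the kind studied in [7, 8]. The term $\ell_a$ comes from the Vandermonde factor. Put
$$d_a=\epsilon_{a+1}-\epsilon_a,\qquad Q_{ab}=\sum_p\frac1{(\epsilon_a+\epsilon_p)(\epsilon_b+\epsilon_p)},\qquad \zeta_a=\frac1{\tau+Q_{aa}} .$$

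**Proposition 4.1.** *For large $w$ and all $N\ge2$, equation (4.1) has a real solution $(\tau,m,\epsilon)$ with $\epsilon_0=w\mu/3$ and*
$$d_a=w+4\log\langle a\rangle+O\big(1+\log(L_a/w)\big),\qquad 1/\tau=d_{N-1}+O(1).$$
*Moreover $\zeta_a\asymp L_a$ and $|\zeta_{a+1}-\zeta_a|\lesssim1/\langle a\rangle$. Each $\epsilon_a$ and each $\zeta_a$ converges as $N\to\infty$.*

*Proof.* We let the equation at $a=0$ define $m$. The remaining equations are
$$d_a(\tau+Q_{a,a+1})=1+\ell_{a+1}-\ell_a\qquad(0\le a<N).\tag{4.2}$$
For $1\le a<N$ put
$$f_a=2\sum_p\prod_{j=-1}^1(\mu+a+j+|p|)^{-1}\asymp1/a .$$
The sum over $a$ telescopes. There are at most $4j$ points with $|p|=j\ge1$, and exactly $4j$ if $j\le N$. Therefore $\sum_{b=1}^af_b=4\log\langle a\rangle+O(1)$.

Consider the complex polydisc $\mathcal P=\{|\theta_a|<1/10,\ |e_a|<\delta_1\}$, where $\delta_1\le1/10$. On it define
$$y_a=w+\sum_{b=1}^af_b(1+\theta_b),\qquad d_a=y_a(1+e_a),\qquad \epsilon_a=\frac{w\mu}3+\sum_{i<a}d_i .$$
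Then $\mathrm{Re}\,d_a\asymp|d_a|\asymp L_a$, and so
$$\mathrm{Re}\,\epsilon_a\asymp L_a\langle a\rangle,\qquad|\epsilon_b-\epsilon_a|\gtrsim L_{a\vee b}|a-b| .\tag{4.3}$$
Define a holomorphic map $(\theta,e)\mapsto(\theta',e')$ by
$$f_a(1+\theta'_a)=y_{a-1}y_a(d_{a-1}+d_a)\sum_p\prod_{j=-1}^1\frac1{\epsilon_{a+j}+\epsilon_p},$$
$$e'_a=\ell_{a+1}-\ell_a=\sum_{b\ne a,a+1}\frac{r_bd_a}{(\epsilon_b-\epsilon_a)(\epsilon_b-\epsilon_{a+1})}-\frac{r_a+r_{a+1}}{d_a}.$$

By (4.3), $|e'_a|\lesssim1/L_a$. Since $|y_i-y_a|\lesssim1+|\log(\langle i\rangle/\langle a\rangle)|$, we also have
$$\frac{\epsilon_{a+j}+\epsilon_p}{y_a(\mu+a+j+|p|)}=1+O\Big(\big(\delta_1+L_a^{-1}\big)\log(2+|p|/a)\Big).\tag{4.4}$$
The left side is bounded away from zero. Summation over $p$ gives $|\theta'_a|\lesssim\delta_1+1/L_a$.

Choose $\delta_1$ small and then $w$ large, so that $\mathcal P$ is mapped into $\frac1{10}\mathcal P$. By Cauchy's estimate the map has Lipschitz constant at most $1/5$ on $\frac12\mathcal P$, in the norm whose unit ball is $\mathcal P$. The iterates of $0$ therefore converge to a real fixed point, uniformly in $N$. Each component of each iterate converges as $N\to\infty$, by dominated convergence. So the same is true of the fixed point.

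At the fixed point $|y_ie_i|\lesssim1$, so $\delta_1$ can be dropped from (4.4). Thus $|\theta_a|\lesssim1/L_a$, which gives the formula for $d_a$.

Define $\tau=1/w-Q_{01}$. The equation $\theta'=\theta$ says that
$$1/y_{a-1}-1/y_a=Q_{a-1,a}-Q_{a,a+1}.$$
Hence $1/y_a=\tau+Q_{a,a+1}$, and $e'=e$ is (4.2). The formula for $1/\tau$ follows from $Q_{N-1,N}\lesssim L_N^{-2}$. The claims on $\zeta_a$ follow from $|Q_{aa}-Q_{a,a\pm1}|\lesssim L_a^{-2}\langle a\rangle^{-1}$ and dominated convergence in these differences. ∎

This fixes the bare parameters of Theorem 1.1, with the stated behaviour of $g_b$.

## 5 From Oscillatory Integral to Probability Measure

A *site* is a pair $\alpha=(c,a)$, and it carries the matrix $S_\alpha$. For a triple of blocks $\mathbf a=(a_1,a_2,a_3)$, and for $a<b$, put
$$X_{\mathbf a}=\frac{\hat S|_{\mathbf a}}{\epsilon_{a_1}+\epsilon_{a_2}+\epsilon_{a_3}},\qquad Y_{cab}=\frac{S_{cb}\otimes1-1\otimes S_{ca}}{\epsilon_b-\epsilon_a}.$$
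Let $\psi(x)=\log(1+ix)-ix$ and $\chi(x)=\psi(x)-x^2/2$. By (4.1) the linear terms cancel. The weight in (3.1) is therefore proportional to $e^{-\frac12(S,\mathsf QS)-V(S)}$, where
$$(S,\mathsf QS)=\tau|S|^2+\sum_{\mathbf a}\mathrm{Tr}X_{\mathbf a}^2,\qquad V=\sum_{\mathbf a}\mathrm{Tr}\,\chi(X_{\mathbf a})-\sum_{c,\,a<b}\mathrm{Tr}\,\psi(Y_{cab}).$$
Explicitly, $\mathsf Q=\zeta^{-1}+\mathsf P$ with
$$(\mathsf PS)_{ca}=\sum_{c'\ne c}\sum_bP_{ab}\,\mathrm{Tr}(S_{c'b})\,1,\qquad P_{ab}=\sum_{i\in I}(\epsilon_a+\epsilon_b+\epsilon_{|i|})^{-2}.$$
By (4.3),
$$P_{ab}\lesssim\frac1{L_{a\vee b}^2\langle a\vee b\rangle},\qquad|P_{a,b+1}-P_{ab}|\lesssim\frac{P_{ab}}{\langle b\rangle}.\tag{5.1}$$
So $\mathsf B=\zeta^{1/2}\mathsf P\zeta^{1/2}$ satisfies $|\mathsf B|^2\lesssim\sum_aL_a^{-2}\langle a\rangle^{-1}\lesssim1/w$. In particular $\frac12\zeta^{-1}\le\mathsf Q\le2\zeta^{-1}$. We write $\mathsf C=\mathsf Q^{-1}$.

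Fix a small $\delta>0$, depending only on $\mu$, and let
$$\mathcal T=\{S\text{ complex}:\ |\mathrm{Im}\,S_\alpha|<\delta L_a\text{ for all }\alpha\}.$$
On $\mathcal T$ we have $\mathrm{Re}\,\sigma_{ca}\gtrsim w\langle a\rangle$, so Lemma 3.2 applies with $\rho\asymp w$. Also, every $X_{\mathbf a}$ and $Y_{cab}$ has $|\mathrm{Im}|\le1/2$. For such a matrix $X$, the bound $\|(1+iX)^{-1}-1\|\lesssim\min(1,|X|)$ gives
$$|\nabla\mathrm{Tr}\,\psi|+|\nabla^2\mathrm{Tr}\,\chi|\lesssim\min(1,|X|),\qquad|\nabla\mathrm{Tr}\,\chi|\lesssim|X|\min(1,|X|).\tag{5.2}$$

We now truncate $V$ analytically. Put $R_v=L_v^{7/4}$. Let $\kappa_v$ be the convolution of $x\mapsto\max(-R_v,\min(x,R_v))$ with the Gaussian density of variance $L_v^2$. It is entire. For $|\mathrm{Im}\,s|\le L_v$ it satisfies
$$|\kappa_v'(s)|\le2,\qquad|\kappa_v(s)|\le2R_v,\qquad|\mathrm{Im}\,\kappa_v(s)|\le2|\mathrm{Im}\,s| .$$
If also $|\mathrm{Re}\,s|\le R_v/2$, then $|\kappa_v(s)-s|\lesssim L_ve^{-L_v^{3/2}/8}$.

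In each term of $V$, let $v$ be the largest block occurring. Apply $\kappa_v$ to the coordinates of the numerator of $X_{\mathbf a}$ or $Y_{cab}$, taken in an orthonormal Hermitian basis. The resulting function $V^\flat$ is holomorphic and bounded on $\mathcal T$. For small $\delta$, (5.2) applies to the truncated matrices too.

**Lemma 5.1.** *On $\mathcal T$ we have $|\nabla_\alpha V^\flat|\lesssim1$ and $|(\mathsf C\nabla V^\flat)_\alpha|\le K_0L_a^{7/8}$. If $S^N$ converges site by site to a point of $\mathcal T$, then $\mathsf C\nabla V^\flat(S^N)$ converges site by site.*

*Proof.* Write $\nabla V^\flat=f^\chi+f^\psi$ according to the two kinds of terms. The truncated matrices satisfy $|X_{\mathbf a}|\lesssim L_v^{3/4}/\langle v\rangle$ and $|Y_{cab}|\lesssim L_b^{3/4}/(b-a)$. Use (5.2), with $\min(1,|X|)\le|X|^{1/8}$ for $\chi$. This gives
$$|f^\chi_\alpha|\lesssim L_a^{-5/32}\langle a\rangle^{-1/8}.$$
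The pair $a<b$ contributes $O(L_b^{-1/4}(b-a)^{-2})$ to $f^\psi$ at each of its two sites. So $|f^\psi_\alpha|\lesssim L_a^{-1/4}$.

A pair term is unchanged when the same multiple of the identity is added at both its sites. Its two contributions to $f^\psi$ thus have opposite traces. Hence $\Phi_j=\sum_{b\le j}\mathrm{Tr}f^\psi_{cb}$ satisfies
$$\Phi_N=0,\qquad|\Phi_j|\lesssim\sum_{b\le j<b'}(b'-b)^{-2}\lesssim\log(2+j).$$
Summation by parts, (5.1) and Proposition 4.1 give
$$|(\zeta\mathsf P\zeta f^\psi)_\alpha|\lesssim\sum_j\frac{\log(2+j)}{\langle j\rangle\langle a\vee j\rangle}\lesssim\langle a\rangle^{-1/2}.$$
Now
$$\mathsf C\nabla V^\flat=\zeta f^\psi+(1+\zeta\mathsf P)^{-1}\big(\zeta f^\chi-\zeta\mathsf P\zeta f^\psi\big).$$
In the norm $\sup_\alpha\langle a\rangle^{1/16}|f_\alpha|$, the operator $\zeta\mathsf P$ is $O(1/w)$ and the last bracket is $O(w^{27/32})$. Since $|\zeta_af^\psi_\alpha|\lesssim L_a^{3/4}$, the bound follows. All series used have summable majorants independent of $N$, which proves the last claim. ∎

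Let $W_t$, $0\le t\le1$, be a Brownian motion with covariance $\mathsf C$ and filtration $\mathcal F_t$, and put $W=W_1$. A *shift* is a complex $h$ with $|h_\alpha|\le3K_0L_a^{7/8}$ for all $\alpha$.

**Lemma 5.2.** *The equation*
$$h=-\int_0^1\mathbb E\big[\mathsf C\nabla V^\flat(W+h)\,\big|\,\mathcal F_t\big]\,dt\tag{5.3}$$
*has a unique solution among random shifts. The iterates of $0$ converge to it geometrically, uniformly in $N$. Let $F$ be holomorphic on $\mathcal T$, and suppose that the supremum of $|F(W+\cdot)|$ over all shifts is integrable. Then*
$$\mathbb E\big[F(W)e^{-V^\flat(W)}\big]=\mathbb E\big[e^{-V^\flat(W)}\big]\;\mathbb E\,F(W+h).\tag{5.4}$$

*Proof.* For $|z|<2$ put
$$V_z(S)=\tfrac{1+z}2V^\flat(S)+\tfrac{1-z}2\overline{V^\flat(S^*)} .$$
Then $V_1=V^\flat$, and $\mathsf C\nabla V_z$ is a shift at every point of $\mathcal T$. In the norm $\max_\alpha|S_\alpha|/(\delta L_a)$, shifts have size $O(w^{-1/8})$. By Cauchy's estimate, $\mathsf C\nabla V_z$ has Lipschitz constant $O(w^{-1/8})$ on $\frac12\mathcal T$. So (5.3) for $V_z$ is a contraction in $L^\infty$, and its solution $h_z$ is holomorphic in $z$.

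For imaginary $z$, the potential $V_z$ is real on Hermitian $S$. Put $U_t(x)=-\log\mathbb Ee^{-V_z(x+W_{1-t})}$, and solve
$$dx_t=dW_t-\mathsf C\nabla U_t(x_t)\,dt,\qquad x_0=0 .$$
The drift is bounded and Lipschitz. This is Föllmer's process [13]: the law of $x_1$ is that of $W$ reweighted by $e^{-V_z}$, and $\nabla U_t(x_t)=\mathbb E[\nabla V_z(x_1)\mid\mathcal F_t]$. Thus $x_1-W=h_z$, and (5.4) holds for $V_z$. Both sides are holomorphic in $z$, so it holds at $z=1$. ∎

It remains to undo the truncation. Put $\Xi=e^{V^\flat-V}$, and let $\bar\Xi$ be the supremum of $|\Xi(W+\cdot)|$ over all shifts. Define the set of large sites and its size by
$$\mathcal L=\{\alpha:|W_\alpha|>R_a/20\},\qquad\mathcal D=\sum_{\alpha\in\mathcal L}|W_\alpha| .$$

**Lemma 5.3.** *If $\mathcal L=\emptyset$, then $|\Xi(W+h)-1|\le e^{-w}$ for every shift $h$. In general $\bar\Xi\le2e^{K\mathcal D^2}$, and*
$$\mathbb E\big[(1+\bar\Xi)\,e^{\mathcal D}\,1_{\mathcal L\ne\emptyset}\big]\le e^{-w}.$$

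*Proof.* Consider a term of $V$ with largest block $v$. If all its sites have $|W_\alpha|\le R_v/20$, then truncation changes its value at $W+h$ by at most $e^{-10L_v}$. There are $O(\langle v\rangle^2)$ terms with a given $v$. This proves the first claim.

Write $W=s+s'$, with $s$ supported on $\mathcal L$ and $s'$ on its complement, and put $S'=s'+h$. The argument just given shows $|V^\flat(S')-V(S')|\le e^{-w}$. Lemma 5.1 gives $|V^\flat(s+S')-V^\flat(S')|\lesssim\mathcal D$. By (5.2),
$$|\mathrm{Tr}[\chi(X+X')-\chi(X)-\chi(X')]|\lesssim|X||X'|\big(|X|^{1/8}+|X'|^{1/8}\big),$$
$$|\mathrm{Tr}[\psi(Y+Y')-\psi(Y')]|\lesssim|Y|\big(|Y|^{1/8}+|Y'|\big).$$
Here unprimed matrices are formed from $s$, and primed ones from $S'$. Since $|S'_\alpha|\lesssim R_a$, summing these bounds with (4.3) gives $O(\sum_\alpha|s_\alpha|^{9/8})$. Therefore
$$1+\bar\Xi\le3\exp\Big(\tfrac12\sum_{\mathbf a}\mathrm{Tr}\big[X_{\mathbf a}(s)^2-\log(1+X_{\mathbf a}(s)^2)\big]+K\sum_\alpha|s_\alpha|^{9/8}\Big),$$
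and the same estimate gives $\bar\Xi\le2e^{K\mathcal D^2}$.

Fix a set $\mathcal L$ with $\nu\ge1$ elements. Multiply the last bound by $e^{\mathcal D}$ and by the Gaussian weight. The exponent is then at most
$$-\tfrac12(s',\mathsf Qs')-(s',\mathsf Ps)-\mathcal U(s)+K\sum_\alpha|s_\alpha|^{9/8},\tag{5.5}$$
where
$$\mathcal U(s)=\tfrac\tau2|s|^2+\tfrac12\sum_{\mathbf a}\mathrm{Tr}\log(1+X_{\mathbf a}(s)^2).$$
For $\alpha\in\mathcal L$ put $q_\alpha=\max(a,|s_\alpha|)$, and let
$$\Sigma=\sum_{\alpha\in\mathcal L}\frac{|s_\alpha|^2}{L(q_\alpha)} .$$
We have $|s_\alpha|\gtrsim L(q_\alpha)^{7/4}$. Hence $\sum_\alpha|s_\alpha|^{9/8}\lesssim w^{-1/2}\Sigma$, and each term of $\Sigma$ is at least $12$.

*Lower bound on $\mathcal U$.* Fix $\alpha\in\mathcal L$, and let $q_\alpha\vee2\nu\le j\le N$. Among the $j+1$ pairs of blocks of the other two colours with sum $j$, at least $j/2$ avoid $\mathcal L$. In each resulting triple, $X_{\mathbf a}(s)$ involves only $s_\alpha$ and has norm at most $1$. The triple therefore contributes $\gtrsim|s_\alpha|^2/(jL_j)^2$ to $\mathcal U$, and it is used for only one $\alpha$. Together with $\tau\asymp1/L_N$, this gives
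$$\mathcal U(s)\gtrsim\sum_{\alpha\in\mathcal L}\frac{|s_\alpha|^2}{L(q_\alpha\vee2\nu)} .$$
The terms with $q_\alpha\ge\nu^{1/4}$ are comparable to those of $\Sigma$. There are at most $6\nu^{1/4}$ other sites, and they contribute at most $6\nu^{3/4}\le\Sigma/2$ to $\Sigma$. Hence $\mathcal U(s)\gtrsim\Sigma$.

*The cross term.* In $(s',\mathsf Ps)$, consider the coupling of $\alpha\in\mathcal L$ to sites in blocks $b$. The part with $b\le q_\alpha$ is
$$\lesssim|s_\alpha|\sum_{b\le q_\alpha}P_{ab}R_b\lesssim|s_\alpha|\log(2+|s_\alpha|)\lesssim|s_\alpha|^{9/8}.$$
The parts with $b>q_\alpha$ add up to $(s',t)$ for a vector $t=t(s)$. By (5.1) and the Cauchy–Schwarz inequality,
$$|\zeta^{1/2}t|\lesssim\sum_{\alpha\in\mathcal L}|s_\alpha|L(q_\alpha)^{-3/2}q_\alpha^{-1/2}\lesssim(\Sigma/w)^{1/2}.$$

Now integrate over all real $s'$. The linear term produces a factor at most $e^{K\Sigma/w}$. The ratio of the Gaussian normalizations is at most $1$, by Fischer's inequality and $\mathsf Q\le1$. What remains of (5.5) is at most $-\Sigma/K$, and $|s_\alpha|^2/L(q_\alpha)\gtrsim|s_\alpha|^{10/7}$. So the integral over each $|s_\alpha|>R_a/20$ is at most $e^{-L_a^{5/2}/K}$. Summing over $\mathcal L$ gives
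$$3\Big(\prod_\alpha\big(1+e^{-L_a^{5/2}/K}\big)-1\Big)\le e^{-w}.\qquad∎$$

Apply (5.4) to $F=\Xi\,\Gamma_O$ and to $F=\Xi$. The common prefactor is non-zero, because $\mathcal Z_1(E)>0$. We obtain the following.

**Theorem 5.4.** *Let $S=W+h$, with $h$ the solution of (5.3), and write $\Xi=\Xi(S)$. Then*
$$\langle O\rangle_N=\frac{\mathbb E\big[\Xi\;\Gamma_O(\epsilon+iS)\big]}{\mathbb E\,\Xi},\qquad\mathbb E|\Xi-1|\le2e^{-w}.\tag{5.6}$$
*The variables $\Xi$ are uniformly integrable in $N$.*

Uniform integrability holds because $\bar\Xi$ is bounded on $\{\mathcal D\le x\}$ and $\mathbb E[\bar\Xi\,1_{\mathcal D>x}]\le e^{-x}$.

## 6 Removal of the Cutoff

We prove parts 1 and 2 of Theorem 1.1. Part 3 is proved in Appendix A.

Let $\beta_t$ be a standard Brownian motion indexed by all sites with $a\ge0$. Extend $\mathsf B$ by zero, and realize all cutoffs on one probability space by
$$W_t=\zeta^{1/2}(1+\mathsf B)^{-1/2}\beta_t .$$
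By Proposition 4.1 and (5.1), $\mathsf B$ converges in Hilbert–Schmidt norm. Hence each $W_\alpha$ converges in $L^2$.

By Lemma 5.1 and induction, each iterate of (5.3) converges in $L^1$, site by site. The iteration converges uniformly in $N$, so $h$ converges in the same sense. Thus every $S_\alpha$ converges in probability. By Lemma 3.2(a), so does the bounded variable $\Gamma_O$.

Each term of $V^\flat-V$ converges in probability too. Fix $v_0$, and consider the event that $|W_\alpha|\le R_{a\vee v_0}/20$ for all $\alpha$. On this event, the terms with largest block $v>v_0$ add up to $O(\sum_{v>v_0}\langle v\rangle^2e^{-10L_v})$. Since $\mathsf C\le2\zeta$, the probability of the event tends to $1$ as $v_0\to\infty$, uniformly in $N$. So $\Xi$ converges in probability, and hence in $L^1$. By (5.6), every moment converges.

Lemma 3.2(b) and (5.6) bound $\langle|T_n|^2\rangle_N$ uniformly in $n$ and $N$. This gives tightness in $H^{-2}(U(1)^3)$. Every moment is bounded in $N$, so the moments pass to every limit point. This proves part 1.

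For part 2, work in the limit $N=\infty$. Put $\mathbf a=(|n_1|,|n_2|,|n_3|)$ and $\epsilon(n)=\sum_c\epsilon_{|n_c|}$. Proposition 4.1 gives $\epsilon(n)\sim4|n|\log|n|$. By Lemma 3.2(b),
$$\epsilon(n)\langle|T_n|^2\rangle=\frac{\mathbb E\big[\Xi\,\big((1+iX_{\mathbf a})^{-1}\big)_{nn}\big]}{\mathbb E\,\Xi}+O\big(\epsilon(n)|n|^{-3/2}\big).$$
Since $\mathbb E|S_\alpha|\lesssim L_a^{7/8}$, we have $X_{\mathbf a}\to0$ in probability as $|n|\to\infty$. The resolvent is bounded by $2$, so the right side tends to $1$. As $T=\sqrt g\,\phi$, part 2 follows. ∎

## 7 Discussions and Remarks

The equation at $a=0$ in (4.1) gives the bare mass explicitly:
$$m=3\Big(\tau\epsilon_0-\sum_p\frac1{\epsilon_0+\epsilon_p}-\ell_0\Big),\qquad\ell_0\sim\tfrac12\log\log N .$$
The sum over $p$ is the melonic counterterm. The term $\ell_0$ is the non-melonic one, with its logarithm softened by asymptotic freedom. Once it is included in the saddle point, the Vandermonde factor couples blocks $a$ and $b$ with strength of order $L_{a\vee b}^{-1}(a-b)^{-2}$. Lemma 5.1 rests on this weak, summable coupling.

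The theorem concerns small positive $g$ and the cubic cutoff, which preserves the unitary invariance of the interaction. We have not proved Borel summability of the perturbation series. Nor have we shown that the limiting Schwinger functions determine the measure, because the bound of Lemma 3.2 grows too fast with the degree for Carleman's criterion.

## Appendix A: Perturbative Check and Non-Gaussianity

Let $w\to\infty$. For fixed $a$, Proposition 4.1 and $\mathbb E|S_\alpha|\lesssim L_a^{7/8}$ give
$$\sigma_{ca}/w\to a+\mu/3$$
in probability. Also $\Xi\to1$ in $L^1$. Both limits are uniform in $N$. By Lemma 3.2(a), the terms of $\Gamma_O$ with the fewest contractions dominate. For $O=|T_n|^2$ this gives
$$\langle|\phi_n|^2\rangle=w\langle|T_n|^2\rangle\to C_n .$$

For $O=T_{000}\bar T_{100}T_{111}\bar T_{011}$ we have
$$\Gamma_O=\mathbb E_\eta\big[\mathsf R_{000,100}\mathsf R_{111,011}+\mathsf R_{000,011}\mathsf R_{111,100}\big].$$
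The second product needs down links in colours 2 and 3, so it is $O(w^{-4})$. The first needs at least one down link in colour 1. If there is only one, it joins blocks $0$ and $1$. At $\sigma_{ca}=w(a+\mu/3)$ the relevant linear parts are
$$\mathsf R_{000,100}:\ \ w^{-1}\eta_{01}\,C_{000}C_{100},\qquad\qquad\mathsf R_{111,011}:\ \ -w^{-2}\bar\eta_{01}\,C_{111}C_{011}.$$
Hence
$$w^2\langle O\rangle=-g\,C_{000}C_{100}C_{111}C_{011}\,(1+o(1)).$$
This agrees with the one-vertex Feynman graph of (1.1).

Every limit point is invariant under diagonal unitary matrices in each colour. Its modes are therefore centred and uncorrelated, and $\langle\phi_n\phi_{n'}\rangle=0$. If it were Gaussian, the four-point function above would vanish. After decreasing $g_0$ if necessary, it does not vanish for any $0<g<g_0$. This proves part 3 and completes the proof of Theorem 1.1. ∎

## References

[1] J. Ben Geloun, V. Rivasseau, *A renormalizable 4-dimensional tensor field theory*, Commun. Math. Phys. 318 (2013) 69.

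[2] J. Ben Geloun, D. Ousmane Samary, *3D tensor field theory: renormalization and one-loop β-functions*, Ann. Henri Poincaré 14 (2013) 1599.

[3] V. Rivasseau, *The Tensor Track, IV*, arXiv:1604.07860.

[4] T. Delepouve, V. Rivasseau, *Constructive tensor field theory: the $T^4_3$ model*, arXiv:1412.5091.

[5] V. Rivasseau, F. Vignes-Tourneret, *Constructive tensor field theory: the $T^4_4$ model*, arXiv:1703.06510.

[6] A. Chandra, L. Ferdinand, *A stochastic analysis approach to tensor field theories*, arXiv:2306.05305.

[7] D. Ousmane Samary, C. I. Pérez-Sánchez, F. Vignes-Tourneret, R. Wulkenhaar, *Correlation functions of just renormalizable tensorial group field theory: the melonic approximation*, arXiv:1411.7213.

[8] V. Lahoche, D. Oriti, V. Rivasseau, *Renormalization of an Abelian tensor group field theory: solution at leading order*, arXiv:1501.02086.

[9] V. Rivasseau, F. Vignes-Tourneret, *Can we make sense out of "Tensor Field Theory"?*, arXiv:2101.04970.

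[10] H. Grosse, A. Sako, *Integrability of $\Phi^4$ matrix model as $N$-body harmonic oscillator system*, arXiv:2308.11523.

[11] B. Eynard, A. Prats Ferrer, *2-matrix versus complex matrix model, integrals over the unitary group as triangular integrals*, arXiv:hep-th/0502041.

[12] V. A. Nguyen, S. Dartois, B. Eynard, *An analysis of the intermediate field theory of $T^4$ tensor model*, arXiv:1409.5751.

[13] H. Föllmer, *Time reversal on Wiener space*, Lecture Notes in Math. 1158 (1986) 119.

[14] N. Barashkov, M. Gubinelli, *A variational method for $\Phi^4_3$*, Duke Math. J. 169 (2020) 3339.

[15] M. Gubinelli, S.-J. Meyer, *The FBSDE approach to sine-Gordon up to $6\pi$*, arXiv:2401.13648.

[16] G. Parisi, *On complex probabilities*, Phys. Lett. B 131 (1983) 393.
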